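# Zariski openness of the Kähler property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-Kähler fibres of a holomorphic family of compact complex manifolds lie exactly over a closed analytic subset of the base. The base has any dimension, and nothing is assumed about the total space or the special fibres. Demailly and Păun had conjectured openness for the countable Zariski topology. We also show that even their weaker statement fails for proper maps with singular fibres. The proof combines their numerical description of the Kähler cone with a superharmonicity property of Kähler classes, a volume bound for Lelong level sets, and a Seshadri criterion valid on all compact complex manifolds.

## 0. Introduction

By a *family* we mean a proper smooth holomorphic map $\pi:\mathcal X\to S$ with connected fibres $X_t$. The set $K$ of points with Kähler fibre is open [KS60], and Hironaka [Hir62] showed that it need not be closed. Demailly and Păun conjectured that it is open for the countable Zariski topology ([DP04], Conjecture 5.2 of the arXiv version). We show that a single analytic set suffices.

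**0.1. Main Theorem.** *Let $\mathcal X\to S$ be a family of compact complex manifolds over a reduced complex space. Then $\{t\in S;\ X_t\text{ is not Kähler}\}$ is a closed analytic subset of $S$.*

**0.2. Corollary.** *If $S$ is irreducible and one fibre is Kähler, all fibres outside a proper analytic subset are Kähler. If moreover $S$ is a compact curve, there are only finitely many exceptions.*

The closest earlier work is that of Liu and Shen [LS26]. They prove analyticity when some Kähler fibre has $h^{2,0}=0$. When all fibres are in Fujiki's class $\mathcal C$, they confine the non-Kähler fibres to countably many local submanifolds. Limits of projective and Moishezon manifolds were studied in [Pop13] and [RT21], and limits with $c_1=0$ in [Li26] and [LS26].

The theorem does not extend across singular fibres.

**0.3. Theorem.** *There is a proper holomorphic map from a complex manifold onto the bidisc $\Delta^2$, smooth over $(\Delta^*)^2$, with the following property. The fibre over $t\in(\Delta^*)^2$ is non-Kähler if $t$ lies on*
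$$\Gamma=\{(e^{-is},e^{s});\ \operatorname{Re}s<0,\ \operatorname{Im}s<0\},$$
*and is projective otherwise. No countable union of proper analytic subsets of $\Delta^2$ contains $\Gamma$.*

Here is the plan of the proof of 0.1. We first show that the Hodge decomposition of $H^2$ cannot degenerate at the boundary of $K$. This provides bounded forms $\theta_t$ on all fibres, whose classes are Kähler for general $t$. To recognize Kähler classes on the other fibres we use the next result, where the indices denote pull-back from the two factors.

**0.4. Theorem.** *Let $X$ be a compact complex manifold, and $E$ the exceptional divisor of the blow-up of the diagonal in $X\times X$. If $\alpha$ and $\alpha_1+\alpha_2-E$ are nef, then $\alpha$ is a Kähler class.*

The main difficulty is that the subvarieties obstructing nefness may have unbounded volume as $t$ varies. We lift them to Grassmann bundles, where they force Lelong numbers of a definite size. We then prove that such Lelong level sets lie in analytic sets of bounded volume (Theorem 3.1). This bound is global in nature, since Bézout estimates fail locally [CS72]. It also holds in spite of the fact that Monge–Ampère masses on Hermitian manifolds can be unbounded [XZ26].

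We do not prove that the exceptional fibres are in the class $\mathcal C$, nor Conjecture 0.7 of [DP04] on nef classes. The invariance of Kähler cones proved in [DP04] applies locally on $K$. Its global form is false by [LS26, Example 9].

## 1. Degrees, generic Kähler cones and cycles

Fibres have dimension $n\ge2$, since curves are Kähler. We put $dd^c=\frac i{2\pi}\partial\bar\partial$, so that $\log|z|^2$ has Lelong number $1$. Positivity of a class refers to $\partial\bar\partial$-cohomology. By Gauduchon's theorem [Gau77], if closed $(1,1)$-forms on the fibres of a family converge uniformly and have pseudo-effective classes, so does their limit.

A *test* on a compact manifold $Y$ consists of a holomorphic map $g:M\to Y$ from a compact connected manifold of dimension $m\ge 1$, and a strictly positive $dd^c$-closed $(m-1,m-1)$-form $\Omega$ on $M$. It assigns to a closed $(1,1)$-form the number $\deg\theta=\int g^*\theta\wedge\Omega$. For a vector bundle $V$, let $\mu(V)$ be the supremum of the slopes of subsheaves of $g^*V$, and put $\mu^+=\max(\mu,0)$. We use four known facts.

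**1.1.** A class is nef if and only if it is pseudo-effective on a desingularization of every irreducible subvariety [Pau98]. By Lamari's duality [Lam99], this holds if and only if its degree is nonnegative for every test.

**1.2.** For every $\varepsilon>0$, the bundle $g^*V$ has a Hermitian metric with mean curvature at most $\mu(V)+\varepsilon$, in the normalization of slopes [LZZ21]. In particular $\mu(V\otimes V')\le\mu(V)+\mu(V')$.

We *refine* a test by passing to a modification $M'\to M$ with the form $\Omega+\varepsilon\Omega'$, where $\Omega'$ is a Gauduchon form on $M'$. As $\varepsilon\to0$, degrees converge, and $\mu(V)$ increases by at most $O(\varepsilon)$.

**1.3.** The Kähler cone of a compact Kähler manifold is a connected component of the set of classes with positive volume on all subvarieties [DP04]. In a family of Kähler manifolds, it follows [DP04, §5] that there are open convex cones $\mathcal K^\circ_t\subset H^{1,1}(X_t,\mathbb R)$ with the following properties. They are invariant under parallel transport by the $(1,1)$-part $\nabla^{1,1}$ of the Gauss–Manin connection. They contain the Kähler cones. They equal the Kähler cones for *general* $t$, that is, locally outside countably many proper analytic sets. We call them the *generic cones*. Their elements are pseudo-effective.

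**1.4.** Let $\mathcal Y\to S$ be a family over a manifold. A *standard family* consists of a holomorphic map $p:B\to S$ from a polydisc, an irreducible analytic set $\mathcal Z\subset B\times_S\mathcal Y$, a desingularization $\mathcal W\to\mathcal Z$ by blow-ups, and a dense Zariski open set $B^\circ\subset B$. Over $B^\circ$ we require that $p$ has constant rank, that $\mathcal W$ is a family, and that no fibre $W_b$ lies in the exceptional set. Thus $W_b$ desingularizes a subvariety of $Y_{p(b)}$. After shrinking $B^\circ$, the volumes of $W_b$ and of the fibres of the centre of $\mathcal W\to\mathcal Z$ are bounded for $b\in B^\circ$ in a compact subset of $B$ [Bar78].

There is a countable list of standard families, with compact sets $Q\subset B$, such that the following holds. The irreducible subvarieties of bounded volume, in the fibres over a compact set, all occur as some $W_b$ with $b\in Q\cap B^\circ$ in finitely many members of the list. Indeed, by Bishop's theorem they form a relatively compact subset of the cycle space [Bar75]. One desingularizes that space and the universal cycle, and repeats the construction on the complement of $B^\circ$.

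**1.5. Lemma.** *If $\dim S=1$, there is a countable set $\Sigma\subset S$ with the following property. If $t_j\to t\notin\Sigma$, and forms with nef classes on $Y_{t_j}$ converge uniformly to $\theta$, then $\theta$ is nef.*

*Proof.* Let $\Sigma$ be the set of values of the constant maps $p$ in the list. Every subvariety of $Y_t$ is then some $W_b$, with $p$ open at $b$. So $\theta$ is pseudo-effective on $W_b$, and 1.1 applies. ∎

## 2. A Seshadri criterion along the diagonal

*Proof of Theorem 0.4.* Let $\theta$ represent $\alpha$, and let $\omega$ be a Hermitian metric. Suppose that $\alpha$ is not Kähler. The Hahn–Banach theorem, used as in [HL83], and the nefness of $\alpha$ give a nonzero positive $dd^c$-closed current $R$ of bidimension $(1,1)$ with $\int\theta\wedge R=0$. Choose such an $R$ with support in an analytic set $Z$ of least dimension. It cannot charge an isolated point of $Z$, so we discard those points. Let $Z_l$ be desingularizations of the components of $Z$, equipped with volume forms.

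Since $\alpha_1+\alpha_2-E$ is nef, for every $\varepsilon>0$ there is a function $\Phi$ on $X\times X$ with
$$\theta_1+\theta_2+dd^c\Phi\ge-\varepsilon(\omega_1+\omega_2).$$
It is smooth off the diagonal and has there a logarithmic pole of Lelong number at least $1$. Let $\rho$ be smooth with $\theta+dd^c\rho\ge-\varepsilon\omega$. We replace $\Phi$ by its regularized maximum with $\rho(x)+\rho(y)-C$. We take $C$ so large that every slice $\Phi(x,\cdot)$ changes by less than $\varepsilon$ in each $L^1(Z_l)$. Put
$$\psi_l(x)=\log\int_{Z_l}e^{\Phi(x,y)}dy,\qquad u_l=\Phi-\psi_l .$$
The tuple $u_\varepsilon(x)=(u_l(x,\cdot))_l$ lies in a fixed compact set $\mathcal U\subset\prod L^1(Z_l)$ of normalized quasi-psh functions. With $P=\theta+\varepsilon\omega+dd^c_x\Phi\ge0$, we have
$$\Theta_l:=\theta+\varepsilon\omega+dd^c\psi_l=\int_{Z_l}e^{u_l}\,(P+d_xu_l\wedge d^c_xu_l)\,dy,\qquad\int\Theta_l\wedge R=O(\varepsilon).$$
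Let $\xi$ be continuous on $Z_l$ with $|\xi|\le1$. Since $dd^c_xu_l=P-\Theta_l$, the moment $a(x)=\int\xi e^{u_l}dy$ satisfies
$$da\wedge d^ca\le\Theta_l,\qquad-2\Theta_l\le dd^ca\le2\Theta_l .$$
Therefore, if $G$ is a polynomial in finitely many moments, every weak limit of $G(u_\varepsilon)R$ is $dd^c$-closed. To see this, pair $R$ with $dd^c(\chi\,G(u_\varepsilon))$ for a test function $\chi$, and use the Cauchy–Schwarz inequality.

Push $R$ to $X\times\mathcal U$ by $x\mapsto(x,u_\varepsilon(x))$, as a vector-valued measure, and take a weak limit. Disintegrating it gives $R=\int R_u\,d\lambda(u)$. The polynomials $G$ are dense in $C(\mathcal U)$, so almost every $R_u$ is positive and $dd^c$-closed. Nefness gives $\int\theta\wedge R_u\ge0$, hence equality for almost every $u$.

By upper semicontinuity of Lelong numbers, $R_u$ is supported in the union of the images of the sets $\{\nu(u_l)\ge1\}$. By [Siu74], this union is analytic of dimension less than $\dim Z$. This contradicts the choice of $Z$. ∎

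## 3. Volumes of Lelong level sets

**3.1. Theorem.** *Let $(\mathcal W,\omega)$ be a Hermitian manifold with a line bundle $L$. Let $W_i$ be compact submanifolds of dimension $w$ and bounded volume, lying in a fixed compact set, with $K_{W_i}\simeq L|_{W_i}$. Let $\psi_i$ be quasi-psh on $W_i$, with $dd^c\psi_i\ge-C\omega$. Then $\{\nu(\psi_i)\ge1\}$ lies in a nowhere dense analytic subset of $W_i$ whose irreducible components have volume bounded independently of $i$.*

We drop the index $i$. "Bounded" means bounded in $i$, and we pass freely to subsequences.

Let $V$ be an analytic set of pure dimension $p\ge1$ and bounded volume in a fixed open set. Let $F:V\to\ell^2$ be holomorphic and not identically zero on any component. Put
$$\varphi=\log|F|^2,\qquad\Lambda_s=dd^c\max(\varphi,s)\wedge[V]\quad(s\in\mathbb R).$$
By Bishop's theorem, near any point there are coordinates for which each projection onto $p$ coordinates is a branched covering of fixed degree $d$, from a piece of $V$ onto a polydisc $D$. Let $u_1\ge\dots\ge u_d$ be the values of $\varphi$ on the fibres of such a projection, and let $c_k$ be a median of $u_k$. Each sum $u_1+\dots+u_k$ is psh.

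The mass of $\Lambda_s$ is controlled by the Laplacians of the functions $\sum_k\max(u_k,s)$ attached to these projections. Conversely,
$$\sum_k\int_{\{a<u_k<b\}}|du_k|^2\le C\int_a^b\|\Lambda_s\|\,ds.\tag{3.2}$$

**3.3. Lemma.** *Suppose that $\sup_s\|\Lambda_s\|=O(H)$ for a sequence $H\ge1$. Then the functions $(u_k-c_k)/H$ are bounded in $L^2_{\rm loc}$. Along a subsequence they converge in $L^1_{\rm loc}$ to functions $v_k$, and each $v_1+\dots+v_k$ is psh.*

*Proof.* Apply (3.2) and the Poincaré inequality to truncations of $u_k$. This shows that $\{|u_k-c_k|>rH\}$ has measure $O(1/r)$. So the normalized partial sums are psh functions bounded in $L^{1/2}$. By the sub-mean value inequality they form a relatively compact family. ∎

A *Gaussian map* attached to $F$ is a map $f=(f_1,\dots,f_N)$ with $N\ge3$, where the $f_j$ are independent Gaussian linear combinations of the components of $F$. The law of $h_f=\log|f|^2-\varphi$ is the same at every point where $F\neq0$.

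**3.4. Lemma.** *If $\sup_s\|\Lambda_s\|$ is bounded, then the expectation of $\sup_s\|h_f\Lambda_s\|$ is bounded on compact sets.*

*Proof.* It suffices to treat one projection, and to slice by the curves $V_y$ lying over $\{|z|<1\}\times\{y\}\Subset D$. Put $\sigma(y)=2+\sum_k\|u_k(\cdot,y)-c_k\|_{L^1}$. By 3.3, $\int\sigma^2dy$ is bounded. On $V_y\cap\{|z|\le3/4\}$, the masses of $dd^c\varphi$ and of all $dd^c\max(\varphi,s)$ are $O(\sigma)$. So it suffices to prove that
$$\mathbb E\sup_{V_y\cap\{|z|\le1/4\}}|h_f|=O(\sigma).$$

The map $\Psi=[F]$ extends holomorphically from the normalization of $V_y$ to $\mathbb P(\ell^2)$. Let $\lambda$ be the sum of its area form and of the area form in $z$. For $x_0$ over $\{|z|\le1/4\}$ and $r\le1$, put $v=(r-\operatorname{dist}(\Psi,\Psi(x_0)))^+$. We claim that $\lambda(\{v>0,\ |z|<3/4\})\ge cr^2$.

If this fails with $c$ small, then $\int|dv|^2\ll r^2$. The length–area method gives a circle $|z|=\text{const}\in(1/4,1/2)$ over which $\int|dv|<r/2$, and over which $v$ vanishes somewhere on each loop. The part of the curve inside this circle passes through $\Psi(x_0)$, and its boundary stays at distance at least $r/2$ from that point. Lelong's area bound gives a contradiction.

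Hence the image of $V_y\cap\{|z|\le1/4\}$ is covered by $O(\sigma/r^2)$ balls of radius $r$. Apply Dudley's entropy bound [Dud67] to the function $|f|/|F|$ on this image. Its supremum has expectation $O(\sqrt{\log\sigma})$, and its modulus of continuity at scale $r$ has expectation $O(r\sqrt{\log(\sigma/r)})$. Taking $r=\tau^2$ and a union bound over the centres of the balls, we get
$$\mathbb P\big(\inf|f|/|F|\le\tau\big)\le C\sigma\tau^{2N-4}+C\tau\sqrt{\log(\sigma/\tau)}\le C\sigma\tau^{1/2}.$$
These two estimates give the required bound. ∎

*Proof of Theorem 3.1.*

**Step 1. Bergman potentials.** We follow [Dem92]. Cover the compact set by finitely many balls $U'_a\Subset U_a$. Take an orthonormal basis of the holomorphic $w$-forms on $W\cap U_a$ that are $L^2$ for the weight $e^{-w\psi}$. In a frame of $L$ it defines a holomorphic map $F_a$ into $\ell^2$. Put $\varphi_a=\log|F_a|^2$. By Hörmander's estimates, $F_a$ vanishes identically on no component. It vanishes wherever $\nu(\psi)\ge1$.

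The differences $\varphi_a-\varphi_b$ are bounded on compact subsets of $U_a\cap U_b$. Indeed, cut off a form near a point $x$, and solve $\bar\partial$ on the Stein manifold $W\cap U_b$ with the weight $w\psi+C|z|^2+w\log|z-x|^2$. This preserves the value at $x$. For forms of top degree, the constant depends only on the ambient data. In particular, the zero sets of the $F_a$ glue to a nowhere dense analytic set $Z\subset W$.

For each $a$, take $w$ Gaussian maps attached to $F_a$, with $N=w+3$, all of them independent. Almost surely they have no zeros off $Z$. For a set $I$ of these maps, define on $W\setminus Z$, in the intersection of the charts involved,
$$T_I=\bigwedge_{f\in I}dd^c\log|f|^2,\qquad M_I(s)=dd^c\max(\varphi_a,s)\wedge T_I .$$
We prove by induction on $j=|I|\le w-1$ that
$$\sup_s\|M_I(s)\|\ \text{ is bounded in probability on compact sets.}\tag{3.5}$$
Assume (3.5) for smaller sets.

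**Step 2. Comparison of charts.** The mass of $T_I$ is bounded in probability. Indeed, its expectation with respect to one map $f$ is $dd^c\varphi_a\wedge T_{I\setminus f}$ on $W\setminus Z$, and this has mass at most $\sup_s\|M_{I\setminus f}(s)\|$.

Let $V_I\subset W\times(\mathbb P^{N-1})^I$ be the closure of
$$\{(x,\lambda);\ x\notin Z,\ \lambda_f\cdot f(x)=0\text{ for all }f\in I\}.$$
By Crofton's formula, its volume is a fixed positive combination of the masses of the $T_J$, $J\subset I$. Likewise, the mass of its current $\Lambda_s$ is a fixed positive combination of the masses of the $M_J(s)$.

Apply Lemma 3.4 to $V_{I\setminus f}$, conditionally on the maps other than $f$. It shows that $\sup_s\|h_fM_{I\setminus f}(s)\|$ is bounded in probability. Now pair $M_I(s)$ with a fixed test form, and integrate by parts. Replacing one map of $I$ by a map from another chart, or $\varphi_a$ by $\varphi_b$, changes this pairing by an amount bounded in probability, uniformly in $s$.

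**Step 3. The maximum principle.** Let $I_a$ be a set of $j$ maps attached to $F_a$. Let $H$ be the largest of the numbers $\sup_s\|M_{I_a}(s)\|_{U'_a}$. If (3.5) fails, we can choose a sequence of samples for which $H\to\infty$, while all the quantities already shown to be bounded in probability stay bounded. By Step 2, the currents $\Lambda_s$ of $V_{I_a}$ then have mass $O(H)$ on every compact subset of $U_a\times(\mathbb P^{N-1})^j$.

Take finitely many projections, with polydiscs $D'\Subset D$, such that compact subsets of the $D'$ control the masses over all the $\overline{U'_a}$. Apply Lemma 3.3 to each projection.

Suppose first that all the limits $v_k$ are constant. Then each $\max(u_k,s)$ is a constant plus $o(H)$ in $L^1(D')$, uniformly in $s$. All masses are then $o(H)$, which is absurd.

So some projections have a nonconstant limit. For each of them, let $k$ be the first index with $v_k$ nonconstant. Then $v_k$ is psh. Put
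$$\tau=c_k+H\max_{\overline{D'}}v_k,$$
and select the projection with the largest $\tau$. For $s\ge\tau$, and for every projection and every index $l$, the function $\max(u_l,s)$ is again a constant plus $o(H)$ in $L^1(D')$. Hence $\sup_{s\ge\tau}\|M_{I_a}(s)\|=o(H)$ on all the $U'_a$. By Step 2, the same holds on all compact subsets of all the $U_a$.

Now apply (3.2) on the larger polydisc $D$ of the selected projection. It shows that $\max(v_k,\max_{\overline{D'}}v_k)$ is constant on $D$. So $v_k$ attains its maximum at an interior point, and is constant. This contradiction proves (3.5).

**Step 4. The volume bound.** Let $Z'$ be a component of $Z$ of codimension $j+1$. For almost every $\lambda$, the fibre $V_\lambda$ of $V_{I_a}$ has pure dimension $w-j$ and contains $Z'\cap U_a$. Since $\varphi_a$ has a logarithmic pole along $Z'$, we have $dd^c\varphi_a\wedge[V_\lambda]\ge[Z']$. Average over $\lambda$ and let $s\to-\infty$. Fatou's lemma and (3.5) bound the volume of $Z'$. ∎

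## 4. Kähler classes near the boundary of the Kähler locus

Let $S$ be a polydisc and assume $K\ne\emptyset$. We identify all the groups $H^2(X_t,\mathbb C)$ with a fixed space $H^2$. For $p=1,2$, let $F^p\subset H^2\otimes\mathcal O_S$ be the saturation of the image of $\mathbf R^2\pi_*\Omega^{\ge p}_{\mathcal X/S}$. Over $K$ this is the Hodge filtration. If $S$ is a disc, the $F^p$ are subbundles.

**4.1. Proposition.** *If $S$ is a disc, then $S\setminus K$ is polar, and $H^2=F^2_t\oplus\overline{F^1_t}$ for every $t\in S$.*

*Proof.* It suffices to prove this on a small disc around any point $0\in\overline K$, since $\overline K$ is then open and closed. Choose a differentiable trivialization in which $T^{0,1}X_t$ depends holomorphically on $t$. Let $\omega_t$ be a smooth family of Gauduchon metrics of volume $1$. All constants below are uniform for $t\in K$ near $0$, and $\|\cdot\|$ is a fixed $L^2$ norm.

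A $(1,1)$-class $\alpha$ has a unique representative $\beta$ with $\beta\wedge\omega_t^{n-1}=m\,\omega_t^n$ and $m$ constant. We call $\beta$ *normalized*, and $m$ the *mass*. If $\alpha$ is pseudo-effective, Green's formula and elliptic regularity give $\|\beta\|_{C^k}\le C_km$.

**Step 1. A variation which increases volumes.** Fix $t\in K$. For $s$ near $t$, let $\alpha(s)\in H^{1,1}(X_s,\mathbb R)$ be the class whose $(1,1)$-component on $X_t$ is $\alpha$. So $\alpha(s)=\alpha+\tau(s)+\overline{\tau(s)}$ with $\tau(s)\in H^{2,0}(X_t)$.

Write $F^1_s$ as the graph of a map $\Xi(s):F^1_t\to H^{0,2}(X_t)$, holomorphic in $s$. By Griffiths transversality, $\Xi(s)=O(|s-t|^2)$ on $H^{2,0}$. Hence $\overline{\tau(s)}=\Xi(s)\alpha+O(|s-t|^3)$. At $s=t$ we get
$$\partial_{\bar s}\alpha=\sigma\in H^{2,0}(X_t),\qquad\partial_s\partial_{\bar s}\alpha=0 .$$
Put $|\sigma|_\alpha^2=\sigma\bar\sigma\alpha^{n-2}/\alpha^n$. Then, again at $s=t$,
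$$\partial_s\log\alpha^n=0,\qquad\partial_s\partial_{\bar s}\log\alpha^n=n(n-1)|\sigma|_\alpha^2.\tag{4.2}$$

The map $\alpha\mapsto\alpha(s)$ sends $\mathcal K^\circ_t$ into $\mathcal K^\circ_s$. To see this, take $s$ and $t$ general. The class of a $p$-dimensional subvariety of $X_s$ is that of an effective cycle $Y$ of $X_t$. The forms $\tau^k\wedge\bar\tau^k\wedge\alpha^{p-2k}$ are positive, so $\alpha(s)^p\cdot Y\ge\alpha^p\cdot Y>0$. The image of $\mathcal K_t^\circ$ is connected and meets $\mathcal K^\circ_s$, so 1.3 applies. The case of arbitrary $s$ and $t$ follows by continuity.

**Step 2. Two estimates.** Let $\alpha$ be Kähler. We claim first that the holomorphic form $\sigma$ satisfies
$$\sup|\sigma|\le Cm\,|\sigma|_\alpha.\tag{4.3}$$
By [Yau78], $\alpha$ contains a Kähler form $\gamma$ with $\gamma^n$ proportional to $\omega_t^n$. Then $\int|\sigma|^2_\gamma\,\omega_t^n=C|\sigma|_\alpha^2$. Pointwise, $|\sigma|\le C|\sigma|_\gamma\operatorname{tr}_{\omega_t}\gamma$. So $\int|\sigma|^{1/2}\le C(m|\sigma|_\alpha)^{1/2}$, and the sub-mean value inequality gives (4.3). This argument applies to every holomorphic $2$-form.

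Next let $\beta(s)$ be the normalized representative of $\alpha(s)$. Put $\xi=\partial_{\bar s}\beta$ and $\zeta=\partial_s\partial_{\bar s}\beta$ at $s=t$. We claim that
$$\|\zeta\|\le C(\|\beta\|+\|\xi\|+\|\sigma\|).\tag{4.4}$$
Let $\kappa$ be the Kodaira–Spencer form. Differentiating the condition that $\beta(s)$ vanishes on $T^{0,1}X_s$ gives
$$\xi^{0,2}=0,\qquad\zeta^{0,2}=-\kappa\lrcorner\,\xi^{1,1}.$$
Since $X_t$ is Kähler, $\xi=\sigma+d\lambda$ for a $(1,0)$-form $\lambda$. We take $\lambda$ orthogonal to the closed $(1,0)$-forms.

Then $\|\lambda\|_{H^1}\le C\|d\lambda\|$ uniformly in $t$. Otherwise, ellipticity would produce in the limit a compact complex manifold with more than $b_1/2$ independent closed holomorphic $1$-forms, which is impossible.

Now $\zeta^{0,2}=\pm\bar\partial(\kappa\lrcorner\lambda)$. Hence $\zeta=\pm2\operatorname{Re}d(\kappa\lrcorner\lambda)+dd^cv$ for some function $v$. Differentiating the normalization twice gives a Laplace equation for $v$. Up to a constant, which is fixed by integrating, its right side is bounded in $L^2$ by the right side of (4.4). This proves the claim.

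**Step 3. A superharmonic function.** Put $\ell(\beta)=\int\beta\wedge\omega_0^{n-1}$. For normalized representatives of pseudo-effective classes and $t$ small, the numbers $\ell(\beta)$, $m$ and $\|\beta\|$ are comparable. Fix $\varepsilon>0$ so that the Lorentzian form $q=\ell^2-\varepsilon\|\cdot\|^2$ satisfies $q\ge\ell^2/2$ on these forms. Decomposing a vector $\eta$ along $\beta$ and its $q$-orthogonal complement gives
$$(\operatorname{Hess}\log q)_\beta(\eta,\eta)\le-c\|\eta\|^2/\|\beta\|^2 .$$
Put
$$G(t,\alpha)=\log q(\beta)-\tfrac1n\log\alpha^n-C_1|t|^2 .$$
Since $\alpha^n\le Cm^n$, we have $e^G\ge cm$. Write $x=\|\xi\|/\|\beta\|$ and $y=|\sigma|_\alpha$. By (4.2), (4.3) and (4.4), along $\alpha(s)$ at $s=t$,
$$\partial_s\partial_{\bar s}G\le C(1+x+y)-cx^2-(n-1)y^2-C_1,\qquad|\partial_sG|\le Cx+C_1|t| .$$
Choose $C_1$ large, and then $\delta>0$ small. We obtain
$$\partial_s\partial_{\bar s}G+\delta|\partial_sG|^2\le-1 .\tag{4.5}$$

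Let $A_t$ be the set of $\alpha\in\overline{\mathcal K_t^\circ}$ such that $\alpha_1+\alpha_2-E$ lies in the closed generic cone of the blow-up of the diagonal. These nonempty closed sets are invariant under parallel transport. Restricting to the blow-up of a point shows that $\alpha^n\ge1$ on them. By continuity, (4.3) and (4.5) hold on $A_t$.

The function $u(t)=\min_{A_t}e^{\delta G}$ is continuous on $K$. By Step 1, applied to both families, $\alpha(s)\in A_s$ whenever $\alpha\in A_t$. So (4.5) shows that $u$ is superharmonic on $K$.

**Step 4. Conclusion.** Let $\Sigma$ be the countable set given by Lemma 1.5 for these two families. We claim that $u\to+\infty$ at every $t\in\partial K\setminus\Sigma$. Otherwise there are general points $t_j\to t$ and classes in $A_{t_j}$ of bounded mass. Their normalized representatives have a limit, which satisfies the hypotheses of Theorem 0.4. Then $t\in K$, which is absurd.

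Let $h\le0$ be subharmonic, with $h\not\equiv-\infty$ and $h=-\infty$ on $\Sigma$. Extended by $-\infty$ outside $K$, the function $h-u$ is subharmonic near $0$. So the complement of $K$ is polar. The mean of $h-u$ on $|t|=r$ is at least $C\log r$. Hence there are points $t\to0$ in $K$, and classes $\alpha\in A_t$, with
$$m\le C\,|\log|t||^{1/\delta}.$$

Suppose that $F^2_0\cap\overline{F^1_0}\neq0$. Then there are unit vectors $\sigma\in F^2_t$ and vectors $\eta\in\overline{F^1_t}$ with $|\sigma-\eta|\le C|t|$. For type reasons $\eta\bar\sigma\alpha^{n-2}=0$. So (4.3) gives
$$c\,m^{-2}\le\sigma\bar\sigma\alpha^{n-2}=(\sigma-\eta)\bar\sigma\alpha^{n-2}\le C|t|\,m^{n-2}.$$
This contradicts the bound on $m$. ∎

Now let $S$ be a polydisc on which the $F^p$ are subbundles. Apply 4.1 to the complex lines that meet $K$. It shows that $K$ is dense, and that the Hodge decomposition of $H^2$, and with it $\nabla^{1,1}$, extends smoothly to $S$. It also shows that polygonal paths can be perturbed into $K$. Therefore the generic cones extend to a parallel family of open cones $\mathcal K^\circ_t$ over all of $S$.

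We call a collection of closed real $(1,1)$-forms $\theta_t$ on the $X_t$ *admissible* if it has three properties:

- the forms $\theta_t$ are locally uniformly bounded;
- their de Rham classes form a smooth section of $\mathcal K^\circ$;
- each $\theta_t$ is the uniform limit of $\theta_s$ along some sequence $s\to t$ in $K$.

**4.6. Proposition.** *Near any point, every smooth section $a(t)$ of $\mathcal K^\circ$ is represented by admissible forms.*

*Proof.* It suffices to bound the mass of $a(t)$ on $K$. We then take normalized representatives on $K$, and limits of them elsewhere. We use the phase argument of Rao and Li, as presented in [LS26, Lemma 1.3], in several variables.

Represent a basis of $H^2$ by closed real $2$-forms on $\mathcal X$. The $(0,2)$-parts of a holomorphic frame of $F^1$ define torsion sections of $R^2\pi_*\mathcal O$. So after multiplication by a holomorphic function $\chi\not\equiv0$ on the base, they become $\bar\partial$-exact on $\mathcal X$. Hence there are smooth families of forms $\eta_t\in a(t)$ and $b_t$ with $\chi(t)\,\eta_t^{0,2}=\bar\partial b_t$.

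The form $\eta_t-2\operatorname{Re}d(b_t/\chi(t))$ has type $(1,1)$. Its mass is $A(t)+\operatorname{Re}(B(t)/\chi(t))$ with $A$ and $B$ smooth. This mass is nonnegative wherever $\chi\neq0$, because $K$ is dense. After a modification of the base, we may assume that locally $\chi=t_1^{e_1}\cdots t_d^{e_d}$.

Fix nonzero values of $t_2,\dots,t_d$, and suppose that $B$ vanishes to order $k<e_1$ at $t_1=0$. On the circle $|t_1|=r$, the leading term of the mass is then $r^{k-e_1}$ times a nonzero trigonometric polynomial of mean zero. This contradicts positivity. So $B$ vanishes to order $e_j$ along $\{t_j=0\}$ for every $j$, and Taylor's formula gives $|B|\le C|\chi|$. ∎

**4.7. Remark.** Let $t_*\in K$ be general. Transport to $t_*$ the values of $a$ on a compact set, along paths of bounded length in that set. They land in a compact subset of the Kähler cone of $X_{t_*}$. Consequently, on a family that is projective over $\mathcal X$, with a relatively ample class $\eta$, the class $Aa+\eta$ lies in the generic cones over that compact set for all large $A$.

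## 5. A slope inequality and the proof of the Main Theorem

The next lemma is a slope version of the loss of positivity in [Dem92].

**5.1. Lemma.** *Let $T$ be a closed positive current in the class of $\theta$ on a compact manifold $W$. Let $(g,M,\Omega)$ be a test, and let $\nu$ be the generic Lelong number of $T$ along $g(M)$. Then $\deg\theta\ge-\nu\,\mu^+(T^*_W)$.*

*Proof.* Blow up the graph of $g$ in $M\times W$, and subtract from the pull-back of $T$ the exceptional divisor with multiplicity $\nu$. By [Dem92], the restriction of the resulting class to this divisor is pseudo-effective. This restriction is $g^*\theta+\nu c_1(\mathcal O(1))$, on the bundle of lines in $g^*T_W$.

So there is a function $\varphi$ on $g^*T_W\setminus0$ with $g^*\theta+dd^c\varphi\ge0$ and $\varphi(x,\lambda v)=\varphi(x,v)+\nu\log|\lambda|^2$. Take the dual of a metric on $g^*T^*_W$ given by 1.2, and put $u(x)=\max_{|v|=1}\varphi(x,v)$.

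Locally, $u$ is the supremum of the functions $\varphi(x,v(x))-\nu\log|v(x)|^2$, where $v$ is constant in a normal holomorphic frame. So the trace of $g^*\theta+dd^cu$ is at least $-\nu(\mu(T_W^*)+2\varepsilon)$. Integrate, and let $\varepsilon\to0$. ∎

Call a subset of $S$ *thin* if it is covered by finitely many sets $p(Q)$, where $Q$ is compact and $p:B\to S$ is a holomorphic map from a manifold, of rank everywhere less than $\dim S$.

**5.2. Theorem.** *Let $\theta_t$ be admissible forms on a family $\mathcal Y\to S$, and let $c>0$. For $t$ near $0$ outside a thin set, every test on $Y_t$ satisfies*
$$\deg\theta_t\ge-c\,\mu^+(T_{Y_t}).$$

*Proof.* Suppose not. Then there are points $t_i\to0$, and tests $g_i:M_i\to Y_{t_i}$, for which $d=\deg\theta_{t_i}$ and $\mu=\mu^+(T_{Y_{t_i}})$ satisfy $d<-c\mu$. We may require that $t_i$ avoids the first $i$ thin sets $p(Q)$ of the list in 1.4.

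Consider all subsequences, and all irreducible subvarieties of bounded volume containing $g_i(M_i)$. Choose such subvarieties with the least dimension $w$. Then $w\ge1$, because $d\neq0$. Along a subsequence, they are the images of fibres $W_i=W_{b_i}$ of one standard family, with $b_i\in Q\cap B^\circ$. By the choice of the $t_i$, the map $p$ is a submersion on $B^\circ$.

By minimality of $w$, the set $g_i(M_i)$ does not lie in the centre of the desingularization for large $i$. After refining the test, which preserves the strict inequality, $g_i$ lifts to $W_i$. The map $T_{W_i}\to T_{Y_{t_i}}$ is generically injective along the lift, so $\mu(T_{W_i})\le\mu$.

Put $k=\deg K_{W_i}$. Then $k+w\mu\ge0$. A saturated subsheaf of the pull-back of $T^*_{W_i}$ has degree equal to $k$ plus the degree of its annihilator. Hence
$$\mu^+(T^*_{W_i})\le k+w\mu.\tag{5.3}$$

We claim that $A\theta_{t_i}-c_1(K_{W_i})$ is pseudo-effective on $W_i$ for all large $A$, uniformly in $i$. Let $D$ be an effective exceptional divisor such that $-K_{\mathcal W}-D$ is relatively ample over $\mathcal Z$. By 4.1, the points of $Q\cap B^\circ\cap p^{-1}(K)$ can be joined to a fixed general point by paths of bounded length in $B^\circ\cap p^{-1}(K)$. As in 4.7, the class $A\theta-c_1(K_{\mathcal W})-D$ therefore lies in the generic cone of $W_b$ at all these points. The same holds on a neighbourhood of $Q$. Since $p$ is open at $b_i$, admissibility lets us pass to the limit $b\to b_i$. This proves the claim.

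Take $A\ge w/c$. Let $T_i$ be a positive current in this class, with generic Lelong number $\nu$ along the image of $M_i$. By 5.1 and (5.3),
$$-\nu(k+w\mu)\le Ad-k<-(k+w\mu).$$
So $\nu>1$. By Theorem 3.1, the image of $M_i$ lies in a subvariety of bounded volume and of dimension less than $w$. This contradicts the choice of $w$. ∎

**5.4. Proposition.** *If $S$ is a connected manifold and $K\neq\emptyset$, then $S\setminus K$ is locally thin.*

*Proof.* By 4.1, $K$ is dense. For $1\le r\le n$, let $\mathcal G_r$ be the Grassmann bundle of $r$-planes in $T_{\mathcal X/S}$, with tautological bundle $F$. Let $\mathcal Y$ be the blow-up of the diagonal in $\mathcal X\times_S\mathcal X$.

We may replace $S$ by a modification and work near a point of it. So we may assume that the Hodge filtrations of all these families are subbundles. Proposition 4.6 gives admissible forms $\theta_t$ on $\mathcal X$. By 4.7, for some $A$ the classes $A\theta-c_1(F)$ on $\mathcal G_r$, and $A(\theta_1+\theta_2)-E$ on $\mathcal Y$, are represented by admissible forms.

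Apply 5.2 to these forms with $c=1/2$, and to $\theta$ with $c=1/(4A)$. Let $t$ lie outside the resulting thin sets, and write $T=T_{X_t}$.

*The class $\theta_t$ is nef and controls slopes.* Take a test on $X_t$, and put $d=\deg\theta_t$ and $\mu=\mu(T)$. Suppose that $\mu>0$. Choose a subsheaf of some rank $r$ with slope close to $\mu$. After refining the test, it defines a lift to $\mathcal G_r$ with $\deg F$ as close to $r\mu$ as we wish.

The vertical tangent bundle of $\mathcal G_r$ embeds as follows:
$$\operatorname{Hom}(F,T/F)\subset\Lambda^{r-1}T\otimes\Lambda^{r+1}T\otimes(\det F)^{-2}.\tag{5.5}$$
By 1.2, its slopes are at most $2r\mu-2\deg F$, up to the error of refinement, and so are arbitrarily close to being nonpositive. In the limit, 5.2 gives $Ad-r\mu\ge-\mu/2$. Thus $\mu\le2Ad$.

If instead $\mu\le0$, then 5.2 on $\mathcal X$ gives $d\ge0$. So in all cases
$$d\ge0,\qquad\mu^+(T)\le2Ad.\tag{5.6}$$

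*The class on the blow-up is nef.* Take a test on $Y_t$. Put $d=\deg(\theta_1+\theta_2)\ge0$ and $e=\deg E$, and assume that $e>0$.

If the image of the test is not contained in $E$, then $\mu^+(T_{Y_t})\le2Ad$ by (5.6). Otherwise $T_{Y_t}|_E$ is a successive extension of $T$, of the bundle (5.5) with $r=1$, and of $F=\mathcal O(E)|_E$. In both cases $\mu^+(T_{Y_t})\le4Ad+e$.

Then 5.2 gives $Ad-e\ge-2Ad-e/2$, that is, $e\le6Ad$. This also holds when $e\le0$. By 1.1, both $\theta_t$ and $6A(\theta_1+\theta_2)-E$ are nef. So $X_t$ is Kähler by Theorem 0.4. ∎

*Proof of the Main Theorem.* By desingularization and Remmert's theorem, we may assume that $S$ is a connected manifold and that $K\ne\emptyset$. Put $N=S\setminus K$. If $\dim S=1$, thin sets are finite, so $N$ is discrete. It follows that in any dimension:

$(*)$ *the preimage of $N$ under a holomorphic disc is discrete or is the whole disc.*

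We argue by induction on $\dim S$. By the local flattening theorem [HLT73], a thin set is covered by finitely many sets $p(Q)$ with $p:B\to S$ holomorphic and $\dim B<\dim S$. One takes for $B$ desingularizations of the exceptional divisors of the local blow-ups. We may take each $Q$ to be a closed ball. By induction $p^{-1}(N)$ is analytic. So 5.4 shows that $N$ is a closed subanalytic set.

Stratify $N$, and call a stratum *maximal* if it is open in $N$. By $(*)$, the complexification of a real-analytic arc in $N$ lies in $N$. Hence maximal strata are complex submanifolds. Let $N_k$ be the union of the closures of the maximal strata of complex dimension $k$. We show by descending induction on $k$ that $N_k$ is analytic.

Let $R\subset N_k$ be a stratum of real dimension $2k-1$. Near a generic point of $R$, the adjacent sheets of $N_k$ are $C^1$ manifolds with boundary $R$. So $R$ is a real hypersurface in a $k$-dimensional complex manifold $V$. By boundary uniqueness, the sheets lie in $V$. By $(*)$, $V\subset N$.

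Since $V$ contains an open piece of a maximal stratum, it does not lie in the analytic set $\bigcup_{l>k}N_l$. Therefore $N_k=V$ near the point. Thus $N_k$ is analytic outside a closed subanalytic set of real dimension at most $2k-2$. By Shiffman's theorem [Shi68], $N_k$ is analytic. Hence so is $N$. ∎

## 6. Families with singular fibres

We prove Theorem 0.3. The fibres are variants of Hironaka's examples, and the degeneration is of Hopf type.

**Construction.** Let $z',z'',z_1,z_2$ be the coordinate points of $\mathbb P^3$, and let $P$ be the blow-up of $z'$ and $z''$. Let $L_j'$ and $L_j''$ be the strict transforms of the lines $z_jz'$ and $z_jz''$. Their normal bundles are trivial. The strict transform $\Pi$ of the plane $z'z''z_2$ contains $L_2'$ and $L_2''$, and misses $L_1'$ and $L_1''$.

Let $C=\mathbb C/(\mathbb Z+i\mathbb Z)$, and consider the homomorphism
$$u:(\mathbb C^*)^2\to C,\qquad u(t)=\frac{\log t_1+i\log t_2}{2\pi i}.$$
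Its kernel meets $(\Delta^*)^2$ in $\Gamma$.

In $P\times\Delta^2$, blow up $\Pi\times\{t_1=0\}$. Then blow up the part over $\{t_2=0\}$ of the strict transform of $\Pi\times\Delta^2$. Call the result $\mathcal P$, and let $g_1,g_2$ denote local equations of the pull-backs of the two exceptional divisors. Near the strict transform of $\Pi\times\Delta^2$, the map $\mathcal P\to\Delta^2$ is smooth, and we can take $g_k=t_k$. Away from the preimage of $\Pi$, we can take $g_k=1$.

Extend $C\times P\times(\Delta^*)^2$ to a principal $C$-bundle over $\mathcal P$, using $x-u(g_1,g_2)$ as local fibre coordinate. The four curves
$$\{0\}\times L_1',\qquad\{0\}\times L_1'',\qquad\{u(t)\}\times L_2',\qquad\{u(t)\}\times L_2''$$
then extend to smooth families over $\Delta^2$, with trivial normal bundles. The points $p_1=(0,z_1)$ and $p_2=(u(t),z_2)$ extend to sections.

Blow up these two sections. The four curves become disjoint, with normal bundles $\mathcal O(-1)^{\oplus3}$ in the fibres. Blow them up, and contract each family of divisors $\mathbb P^1\times\mathbb P^2$ onto the factor $\mathbb P^2$, by the Fujiki–Nakano criterion [FN71]. This gives a manifold $\mathcal X$, proper over $\Delta^2$ and smooth over $(\Delta^*)^2$.

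**Fibres with $u(t)\neq0$.** Let $H$ be the hyperplane class, and let $E',E'',E_1,E_2$ be the divisors over $z',z'',p_1,p_2$. Consider the strict transform on $X_t$ of
$$H-\tfrac14(E'+E'')-\tfrac45(E_1+E_2).$$
It is ample on the fibres of $X_t\to C$ other than those over $0$ and $u(t)$. Near each of these two fibres, $X_t$ is isomorphic to part of a toric manifold. Its fan is the normal fan of the polyhedron of this class, namely
$$x_k\ge0,\quad x_1+x_2+x_3\le1,\quad x_1,x_2\le\tfrac34,\quad y\ge0,\quad x_1+x_2+x_3+y\ge\tfrac45 .$$
Indeed, the last inequality cuts off exactly the two edges of length $3/4$ that correspond to the flipped curves. So the class is relatively ample over $C$, and $X_t$ is projective.

**Fibres with $u(t)=0$.** Let $R$ be the strict transform of $\{0\}\times z_1z_2$. Let $R'$ be the strict transform of $\{x\}\times z'z''$ for some $x\ne0$. Both are disjoint from the flipped curves. Before the flips, we have in homology
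$$R+R'=L_1'+L_2''.$$
A Kähler class on $X_t$ would correspond to a class that is positive on $R$ and $R'$ and negative on $L_1'$ and $L_2''$. So $X_t$ is not Kähler.

**Density of $\Gamma$.** Along the ray $s=-r(1+i\sqrt2)$, the monomial $t_1^at_2^b$ has modulus $e^{-r(a\sqrt2+b)}$. These exponents are distinct, so no nonzero power series vanishes on $\Gamma$. A proper analytic subset of $\Delta^2$ therefore meets $\Gamma$ in a countable set, and countably many of them cannot cover $\Gamma$. ∎

**6.1. Remark.** Fixing $t_2\neq0$ gives a degeneration over a disc whose smooth fibres are projective, except along a geometric progression tending to $0$.

## References

[Bar75] Barlet, D. — *Espace analytique réduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie*, Lecture Notes in Math. **482** (1975).

[Bar78] Barlet, D. — *Majoration du volume des fibres génériques et forme géométrique du théorème d'aplatissement*, Séminaire Lelong–Skoda 1978/79, Lecture Notes in Math. **822**.

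[CS72] Cornalba, M., Shiffman, B. — *A counterexample to the "transcendental Bezout problem"*, Ann. of Math. **96** (1972).

[Dem92] Demailly, J.-P. — *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. **1** (1992).

[DP04] Demailly, J.-P., Păun, M. — *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. **159** (2004).

[Dud67] Dudley, R. M. — *The sizes of compact subsets of Hilbert space and continuity of Gaussian processes*, J. Funct. Anal. **1** (1967).

[FN71] Fujiki, A., Nakano, S. — *Supplement to "On the inverse of monoidal transformation"*, Publ. RIMS **7** (1971/72).

[Gau77] Gauduchon, P. — *Le théorème de l'excentricité nulle*, C. R. Acad. Sci. Paris **285** (1977).

[HL83] Harvey, R., Lawson, H. B. — *An intrinsic characterization of Kähler manifolds*, Invent. Math. **74** (1983).

[Hir62] Hironaka, H. — *An example of a non-Kählerian complex-analytic deformation of Kählerian complex structures*, Ann. of Math. **75** (1962).

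[HLT73] Hironaka, H., Lejeune-Jalabert, M., Teissier, B. — *Platificateur local en géométrie analytique et aplatissement local*, Astérisque **7–8** (1973).

[KS60] Kodaira, K., Spencer, D. C. — *On deformations of complex analytic structures III*, Ann. of Math. **71** (1960).

[Lam99] Lamari, A. — *Courants kählériens et surfaces compactes*, Ann. Inst. Fourier **49** (1999).

[Li26] Li, M.-L. — *Smooth limits of compact Kähler manifolds with vanishing first Chern class, I*, arXiv:2611.11925.

[LZZ21] Li, C., Zhang, C., Zhang, X. — *Mean curvature positivity and rational connectedness*, arXiv:2112.00488.

[LS26] Liu, K., Shen, Y. — *Families of compact complex manifolds with a Kähler fibre*, arXiv:2612.03350.

[Pau98] Păun, M. — *Sur l'effectivité numérique des images inverses de fibrés en droites*, Math. Ann. **310** (1998).

[Pop13] Popovici, D. — *Deformation limits of projective manifolds: Hodge numbers and strongly Gauduchon metrics*, Invent. Math. **194** (2013).

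[RT21] Rao, S., Tsai, I-H. — *Deformation limit and bimeromorphic embedding of Moishezon manifolds*, Commun. Contemp. Math. **23** (2021).

[Shi68] Shiffman, B. — *On the removal of singularities of analytic sets*, Michigan Math. J. **15** (1968).

[Siu74] Siu, Y.-T. — *Analyticity of sets associated to Lelong numbers and the extension of closed positive currents*, Invent. Math. **27** (1974).

[XZ26] Xia, M., Zhang, K. — *A counterexample to the bounded mass property*, arXiv:2608.21053.

[Yau78] Yau, S.-T. — *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I*, Comm. Pure Appl. Math. **31** (1978).
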